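\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Eu}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}

\title{Relational structures with finitely many orbits and their profiles:\\
The gap below exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{profile} $\varphi_R(n)$ of a relational structure $R$ is its number of $n$-element substructures up to isomorphism. We classify the slowly growing profiles of structures of finite signature whose automorphism group has finitely many orbits on points, such as vertex-transitive graphs and hypergraphs.

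Either $\varphi_R(n)\geq c^n$ for large $n$, where $c>1$ depends only on the arity and the number of orbits, or the age of $R$ is built from three explicit kinds of pieces. In the second case $\varphi_R$ is of polynomial growth, or $\log\varphi_R(n)$ has order $n^{k/(k+1)}$ or $n/(\log\cdots\log n)^{1/k}$ for an integer $k$. If the group is primitive, the profile is constantly $1$ or at least exponential. Thus the growth theorems of Macpherson, Simon and Braunfeld for oligomorphic groups have counterparts which need neither oligomorphy nor homogeneity.

\medskip\noindent\textbf{Keywords:} Relational structure, profile, vertex-transitive graph, primitive group, intermediate growth, monadic stability.
\end{abstract}

\section*{Introduction}

This paper concerns the jumps in the growth of the profile of a relational structure. These jumps have been studied in two settings.

The first is that of arbitrary structures, where the theory is most developed in the polynomial range. In finite signature, a polynomially bounded profile has an integer degree~\cite{Pou}. Pouzet and Thi\'ery~\cite{PT} proved quasi-polynomiality for structures with a finite monomorphic decomposition. For graphs, the jump above polynomial growth was studied by Macpherson~\cite{Mac2} and by Balogh, Bollob\'as, Saks and S\'os~\cite{BBSS}.

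The second is that of oligomorphic groups~\cite{Cam}. The number of orbits of such a group on $n$-element sets is the profile of a homogeneous structure, and here the whole subexponential range is understood. Macpherson~\cite{Mac1} proved that the orbital profile of a primitive group is constantly $1$ or at least exponential. Falque and Thi\'ery~\cite{FT} classified the groups of polynomial growth. Building on work of Simon~\cite{Sim} and Lachlan~\cite{Lac}, Braunfeld~\cite{Bra} proved that the subexponential growth rates form a discrete scale, followed by a gap. This confirmed a conjecture of~\cite{Mac2}.

Braunfeld asked whether the exponents $k/(k+1)$ in this scale persist for arbitrary structures of finite signature. Without symmetry they do not (Example~\ref{ex:squares}). We show that very little symmetry is needed: \emph{the whole scale, and a gap after it, persist as soon as the automorphism group has finitely many orbits on points} (Theorem~\ref{thm:main}). This covers all vertex-transitive graphs, digraphs and uniform hypergraphs, and in particular Cayley graphs for arbitrary generating sets. The theorem also describes the structures below the gap. We then obtain Macpherson's dichotomy for every infinite structure with a primitive automorphism group (Theorem~\ref{thm:prim}), and a consequence for finite graphs (Corollary~\ref{cor:finite}).

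These statements do not follow from those on groups. Our groups may have infinitely many orbits on pairs. Even when the group is oligomorphic, the profile may be linear while the orbital profile is exponential (Example~\ref{ex:cells}). Accordingly, two pieces appear in the classification which do not occur for groups of subexponential growth: chains of cells of size at least two, and thin lines. Our exponential constants are not sharp, and we determine only the order of $\log\varphi_R$. For orbital profiles, sharper forms of both are in~\cite{Sim,Bra}.

Several ideas come from earlier work. Finding linear orders locally and gluing them is Simon's strategy~\cite{Sim}. The decomposition by forking goes back to Baldwin and Shelah~\cite{BS} and Lachlan~\cite{Lac}, and its quantifier-free form is related to the flips of~\cite{OPPT,PrT}. What has to be supplied is a way to do all this with quantifier-free information, and without the finiteness which $\omega$-categoricity provides.

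Section~\ref{sec:results} contains the definitions and statements. Section~\ref{sec:chains} confines instability to chains of cells. Section~\ref{sec:split} decomposes what remains and shows that the decomposition terminates. Section~\ref{sec:lines} treats the pieces of infinite diameter. The theorems are proved in Sections~\ref{sec:main} and~\ref{sec:prim}. The examples of Appendix~\ref{sec:examples} show the role of the hypotheses and can be read first.

\section{Profiles of structures with finitely many orbits}\label{sec:results}

\subsection{Profiles, types and connectivity}

Unless otherwise stated, $R=(E,(\rho_i)_{i\in I})$ has finite signature and arity at most $m$, where $m\ge2$. Tuples are finite and have distinct entries, and we often identify them with their ranges. We may assume that relations hold only on such tuples.

We write $a\equiv_A a'$, and say that $a$ and $a'$ have the same \emph{type over $A$}, if $a\mapsto a'$ together with the identity on $A$ is a local isomorphism. For $A=\emptyset$ we call $a'$ a \emph{copy} of $a$. Types are thus quantifier-free; first-order types are called \emph{complete types}. A \emph{reduct} of $R$ is a structure on $E$ whose relations are quantifier-free definable in $R$. The \emph{age} of $R$ is the set of isomorphism types of its finite restrictions.

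An \emph{edge} is a tuple satisfying one of the relations. Paths, distances and components refer to the hypergraph of edges. A subset is \emph{connected} if the restriction to it is. A \emph{sum} of structures is their disjoint union, with no new edges.

For infinite $R$ put
\[
\Phi_R(n)=\sum_{i\le n}\varphi_R(i),\qquad \gr(R)=\liminf_{n\to\infty}\varphi_R(n)^{1/n}.
\]
We write $f\lesssim g$ for $f=O(g)$, and $f\asymp g$ if $f\lesssim g\lesssim f$. The $r$-fold iterated logarithm is $\log_r$.

\subsection{Slender structures and the main results}

For a linear order $L$ and $k\ge1$, let $\Ch_k(L)$ be the structure on $L\times\{1,\dots,k\}$ with the following relations: a unary relation for each value of the second coordinate, equality of first coordinates, and the $2k$-ary relation $\{(u_i,u_j):i<j\}$, where $u_i=((i,1),\dots,(i,k))$. The order between two tuples $u_i,u_j$ is visible only when both are entirely present.

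A \emph{line} is a connected structure with finitely many orbits which admits a surjection $\pi$ onto $\Z$, with fibres of bounded size, such that $d(x,y)-|\pi(x)-\pi(y)|$ is bounded. It is \emph{thin} if, for some constant $e$, each finite connected set $S$ contains every point $v$ with
\[
\min\pi(S)+e\le\pi(v)\le\max\pi(S)-e .
\]

The class of \emph{slender} structures is the least class which contains the finite structures, the structures $\Ch_k(L)$ and the thin lines, and is closed under reducts and under sums whose summands have finitely many isomorphism types.

\begin{theorem}\label{thm:main}
For all $m$ and $t$ there is $c(m,t)>1$ with the following property. Let $R$ be an infinite structure of finite signature and arity at most $m$, such that $\Aut R$ has at most $t$ orbits on points. The following are equivalent:
\begin{itemize}
\item[(a)] $\gr(R)<c(m,t)$;
\item[(b)] $\varphi_R(n)^{1/n}\to1$;
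\item[(c)] $R$ has the same age as a slender structure;
\item[(d)] for some integer $d\ge0$, or some integers $k,r\ge1$,
\[
\varphi_R(n)\asymp n^d,\quad\text{or}\quad \log\varphi_R(n)\asymp n^{k/(k+1)},\quad\text{or}\quad \log\varphi_R(n)\asymp \frac{n}{(\log_r n)^{1/k}}.
\]
\end{itemize}
\end{theorem}

All the rates in (d) occur, already for iterated wreath products~\cite{Bra}. The constant has to depend on both $m$ and $t$ (Example~\ref{ex:constants}).

\begin{theorem}\label{thm:prim}
Let $R$ be an infinite relational structure, of any signature, whose automorphism group is primitive. Either $\varphi_R(n)=1$ for all $n$, or $\gr(R)>1$. In the second case, $\gr(R)\ge c(m,1)$ if the signature is finite of arity at most $m$.
\end{theorem}

\begin{corollary}\label{cor:finite}
There is an absolute constant $c>1$ with the following property. Let $\mathcal F$ be an infinite set of pairwise non-isomorphic finite vertex-primitive graphs, none of which is a complete graph, a cycle, or the complement of one of these. For all large $n$, at least $c^n$ graphs of order $n$, up to isomorphism, are induced subgraphs of members of $\mathcal F$.
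\end{corollary}

\subsection{Results used in the proofs}

We use standard facts on indiscernible sequences and on forking in stable theories~\cite{TZ}. We also use Neumann's lemma: a permutation group without finite orbits can move any finite set off any other. A structure is \emph{monadically stable} (or \emph{monadically NIP}) if all expansions of models of its theory by unary relations are stable (or NIP). Three further results are needed.

\medskip\noindent\textbf{Fact 1} (Pouzet; see~\cite[Theorem~1.1]{PT}). The profile of an infinite structure is non-decreasing. If the signature is finite and $\varphi_R$ is polynomially bounded, then $\varphi_R(n)\asymp n^d$ for an integer $d$.

\medskip\noindent\textbf{Fact 2} (Braunfeld and Laskowski~\cite[Theorem~1.3 and Sections~2--3]{BL}). If $\gr(R)<\infty$, then $R$ and its restrictions are monadically NIP. A monadically NIP structure in which no atomic formula has the order property is monadically stable.

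\medskip\noindent\textbf{Fact 3} (Baldwin and Shelah~\cite{BS}; see~\cite[Fact~2.8]{BL2}). In a monadically stable theory, two tuples are independent over a set $F$ as soon as each entry of one is independent of each entry of the other. Dependence over $F$ is an equivalence relation on the points which are not algebraic over $F$.

\medskip
Our exponential lower bounds all come from the next lemma.

\begin{lemma}\label{lem:code}
Fix $\ell$ and $p$. Suppose that for every $n$ there are $2^n$ subsets of $E$ of size at most $\ell n+p$, each with at most $p$ named points, which are pairwise non-isomorphic as structures with constants. Then $\gr(R)\ge2^{1/\ell}$.
\end{lemma}
\begin{proof}
Forgetting the names loses a factor polynomial in $n$, and $\varphi_R$ is non-decreasing.
\end{proof}

\section{Chains of cells}\label{sec:chains}

Let $(u_i)_{i\in L}$ be pairwise disjoint $k$-tuples of $E$, called \emph{cells}, indexed by a linear order. For a finite $S\subseteq E$, choose an injection $\sigma$ from $\{i:u_i\cap S\neq\emptyset\}$ to $L$ which is increasing on $\{i:u_i\subseteq S\}$. The associated \emph{slide} is the map on $S$ which sends the $j$-th entry of $u_i$ to the $j$-th entry of $u_{\sigma(i)}$ and fixes the points outside the cells. The family is a \emph{chain} if:
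\begin{itemize}
\item[(C1)] every slide is a local isomorphism;
\item[(C2)] some permutation of the cells, extended by the identity, is not an automorphism.
\end{itemize}

A permutation of the cells acts as a slide on any finite set containing at most one whole cell. Hence some edge contains two whole cells, and $2k\le m$. There is also a set $F$ of at most $m$ points outside the cells over which the chain is \emph{asymmetric}: some permutation of the cells, together with the identity on $F$, is not a local isomorphism. By (C1), any $m$ cells witness this, through a transposition of two consecutive ones.

Two formulas $\chi(x;p)$ and $\psi(x,y;p)$ \emph{define a chain} if the ranges of the solutions of $\chi$ are pairwise equal or disjoint, $\psi$ orders these ranges linearly, and every choice of one solution per range is a chain. As the arity is bounded, this is a first-order condition on $p$.

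\subsection{From the order property to a chain}

No assumption on automorphisms is made in this subsection.

\begin{proposition}\label{prop:local}
There is $c_1(m)>1$ with the following property. Suppose that $\gr(R)<c_1(m)$, and that an atomic formula has the order property in a restriction $M$ of $R$. Then one pair of formulas defines, for suitable parameters, chains of $R$ with arbitrarily many cells inside $M$.
\end{proposition}

\begin{proof}
Put $s=3m^2+3m$ and $c_1(m)=2^{1/(m2^s)}$. We may work in a highly saturated and homogeneous elementary extension of $(R,M)$. Sequences are indexed by $\Q$, and indiscernibility is first-order.

Say that $(y_i)$ \emph{separates} $(z_i)$ if, for some finite $F$, the sequence $(y_i,z_i)$ is indiscernible over $F$ and $z_{-1}\not\equiv_{Fy_0}z_1$. This relation is symmetric. The order property gives a sequence $(z_i)$ of tuples from $M$, of length at most $m$, which separates itself. Let $(u_i)$ be a separator of $(z_i)$ of least length $k$. Let $(w_i)$ be a separator of $(u_i)$ of least length $k'$. Then $k,k'\le m$. Constant entries can be moved into $F$, so we assume there are none.

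Let $H$ be the group of those permutations $\sigma$ of the $k$ coordinates such that $\sigma u_0\equiv_Fu_0$ for every finite $F$ over which $(u_i)$ is indiscernible. By Ramsey's theorem and compactness, we may assume that $t_i=z_i\cup u_i\cup w_i$ is indiscernible over a single finite set $F$ which witnesses both separations, and that $\sigma u_0\not\equiv_Fu_0$ for $\sigma\notin H$.

By NIP (Fact~2), the type of $t_i$ over any finite set is eventually constant as $i\to\infty$ and as $i\to-\infty$. Call a $k$-tuple $d$ \emph{good} if $d\equiv_{Ft_i}u_0$ whenever $|i|$ is large. Each $u_i$ is good. We shall prove that the good tuples form a chain.

\smallskip
We first repeat a given finite set $c\supseteq t_0$ along a sequence. Choose $N$ beyond which the types of $t_i$ and $t_{-i}$ over $Fc$ are constant. The translations $i\mapsto i+2Nj$, for integers $j\geq 0$, extend to automorphisms over $F$. From the images of $c$, extract a sequence indiscernible over $F$. Add its constant entries to $F$ to form $F'$, and call what remains $(v_j)_{j\in\Q}$. Each $v_j$ contains a copy $t'_j=z'_j\cup u'_j\cup w'_j$ of $t_0$, and $(t'_j)$ has the same complete type over $F$ as $(t_j)$.

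Consider tuples $d$ from $F'\cup\bigcup_{0<j<1}v_j$. Call $d$ \emph{$u$-like} if it has the type of $u'_{1/2}$ over $Ft'_0$ and over $Ft'_1$. Define \emph{$w$-like} in the same way.

\smallskip\noindent\textbf{Claim 1.} \emph{A $u$-like or $w$-like tuple lies in a single $v_j$. The $u$-like tuples are exactly the images in the $v_j$ of the good tuples of $c$.}

If $d$ is $u$-like, then $z'_0\not\equiv_{Fd}z'_1$. As $i$ goes from $0$ to $1$, the type of $z'_i$ over $Fd$ therefore changes across some index $j$. On a small interval around $j$, the coordinates of $d\cap v_j$ give a separator of $(z'_i)$, with the other entries of $d$ as parameters. Minimality of $k$ gives $d\subseteq v_j$. The argument for $w$-like tuples uses $k'$. The second assertion follows from the choice of $N$. In particular, good tuples avoid $F$.

\smallskip
Say that two tuples \emph{resemble} each other if they have the same type over $F'v_0$ and over $F'v_1$. If tuples in $v_j$ and $v_{j'}$, with $j\ne j'$, are replaced by resembling tuples in the same $v_j$ and $v_{j'}$, their joint type over $F$ is unchanged.

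\smallskip\noindent\textbf{Claim 2.} \emph{We have $k'=k$ and $(u_0,u_1)\not\equiv_F(u_1,u_0)$. Every $u$-like tuple resembles $u'_{1/2}$.}

Let $d_j\subseteq v_j$ be corresponding $u$-like or $w$-like tuples, such that the type of $(u'_j,d_{j'})$ over $F$ determines the order of $j$ and $j'$. We show that some enumeration of $d_{1/2}$ resembles $u'_{1/2}$. Suppose not. Encode a binary word by taking $u'_j$ or $d_j$ at increasing indices, and name $F',v_0,v_1$. If $|d_j|\le k$, Claim~1 shows that the letters $u'_j$ are exactly the ranges of the tuples resembling $u'_{1/2}$. Among the remaining points, the letters $d_j$ are recognized in the same way. If $|d_j|>k$, recognize the $d_j$ first. The relative order of any two letters of different kinds is then visible, so the word is recovered. Lemma~\ref{lem:code} gives $\gr(R)\ge2^{1/m}$, a contradiction.

Taking $d_j=w'_j$ proves the first sentence of the claim. We may then take for $d_j$ any $u$-like tuple, and find that some $\sigma d_{1/2}$ resembles $u'_{1/2}$. Since $d_{1/2}\equiv_Fu_0$, we have $\sigma\in H$. Hence $d_{1/2}$ itself resembles $u'_{1/2}$.

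\smallskip
Let $\psi(x,y)$ describe the type of $(u_0,u_1)$ over $F$. Consider a family of $k$-sets in a finite set $S$, each with some allowed enumerations. Call it \emph{regular in $S$} if the sets are disjoint and, for all choices of allowed enumerations, $\psi$ gives one and the same linear order on them and all slides within $S$ are local isomorphisms.

\smallskip\noindent\textbf{Claim 3.} \emph{If $|c|\le s$, the ranges of the good tuples of $c$, with their good enumerations, are regular in $c$.}

Let $r$ be the number of these ranges, so $1\le r\le2^s$. Encode a binary word using two letters: a whole $v_j$, or $r$ successive tuples $u'_j$. Name $F',v_0,v_1$. In the resulting structure, consider the ranges of $u$-like tuples. Say that one precedes another if they are distinct and $\psi$ holds for some $u$-like enumerations. By Claim~2, ranges in different $v_j$ are ordered by their indices. So those in the $i$-th letter have between $(i-1)r$ and $ir-1$ predecessors, and the family of ranges in the $i$-th letter can be recognized.

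For a letter of the second kind this family is regular in the whole structure. Indeed, a $u$-like re-enumeration of $u'_j$ belongs to $H$, so it induces an automorphism. A slide can be performed by moving one cell, or part of a cell, at a time along $\Q$. Moves without crossings preserve types by indiscernibility. Each crossing involves a proper part of a cell, which is too short to separate $(u_i)$.

If the claim failed, the family would not be regular for any letter of the first kind. The word could then be recovered, giving $\gr(R)\ge c_1(m)$. This proves Claim~3.

\smallskip
Each instance of disjointness, of linearity, or of (C1) for one edge involves at most $3m^2$ points. So the ranges of all good tuples form a chain, for any choice of good enumerations. Let $\chi(x)$ say that $x\equiv_{Fu_{-1}u_1}u_0$. A solution distinguishes $u_{-1}$ from $u_1$ over $F$. By (C1) it enumerates a cell between them, and by the choice of $F$ and $H$ this enumeration is good. Thus $\chi$ and $\psi$ define the interval between $u_{-1}$ and $u_1$, which is a chain.

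Finally, $z_i$ distinguishes $u_{i-\delta}$ from $u_{i+\delta}$ over $F$ for every $\delta>0$, so it contains a cell between them. Hence infinitely many cells of the interval lie in $M$. The proposition follows by elementarity.
\end{proof}

\subsection{Gluing and cutting down}

Put $K=m(4m+2)$. A cell of a chain is \emph{inner} if at least $K$ cells lie on each side of it. The inner cells form an interval, so they satisfy (C1).

\begin{lemma}\label{lem:agree}
If inner cells $u$ and $u'$ of two chains $\B$ and $\B'$ meet, they have the same range.
\end{lemma}

\begin{proof}
By symmetry it suffices to rule out a point $y\in u'\setminus u$. Let $F$ be a set of least size, outside the cells of $\B'$, over which $\B'$ is asymmetric. At most $4m+1$ cells of $\B$ are separated from $u$ by fewer than $2m$ cells. Choose $m$ cells of $\B'$ on each side of $u'$ which avoid all of these. Let $v,w$ be the two chosen cells nearest to $u'$, one on each side, and let $Q$ be the union of the others. Asymmetry gives
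\[
v\not\equiv_{FQu'}w .
\]

Consider a side of $u$ in $\B$ whose cells do not contain $y$. At most $2m-1$ cells other than $u$ meet $u'\cup F$. So on this side there is a cell $b$ avoiding $u'\cup F$, which comes before every cell meeting $Qvw$. List the cells from $u$ up to $b$ which meet $u'\cup F$. Move each to the next one in the list, and the last to $b$. This gives a slide $f$ on $FQvwu'$ which fixes $Qvw$ and $y$. The last moved cell meeting $u'$ is sent to a cell avoiding $u'$, so $f(u')\ne u'$ as sets.

The chosen cells are asymmetric over $f(F)$. If $f(F)$ met a cell of $\B'$, then $\B'$ would be asymmetric over the part of $f(F)$ outside its cells, contrary to minimality. So $f(F)$ avoids $\B'$. Since $v\not\equiv_{f(F)Qf(u')}w$, condition (C1) forces $f(u')$ to be a cell of $\B'$. It contains $y$, so it equals $u'$, a contradiction.
\end{proof}

Link two ranges if they are inner cells of a common chain, and consider the equivalence relation which these links generate. A class is \emph{large} if it contains the inner cells of an infinite chain.

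\begin{lemma}\label{lem:glue}
Every large class can be ordered, and its cells enumerated, so as to form a chain.
\end{lemma}

\begin{proof}
Let $\B$ and $\B'$ be families satisfying (C1), with $\B$ infinite. Assume that their cells are pairwise equal or disjoint as sets, and that they share a cell. We claim that any finite set $Y$ of cells of $\B\cup\B'$ can be mapped onto cells of $\B$ by a local isomorphism which fixes all points outside $\B\cup\B'$.

If $\B\cap\B'$ is infinite, slide $Y\cap\B'$ into it. Otherwise slide $Y\cap\B$ into $\B\setminus\B'$, and then slide $Y\setminus\B$ along $\B'$ so that one of its cells becomes a shared cell. This decreases $|Y\setminus\B|$, and the claim follows by induction.

Pulling back the order and the enumerations from $\B$, and using compactness, we make $\B\cup\B'$ satisfy (C1). Iteration and another use of compactness give (C1) for the whole class. Infinitely many cells of the original infinite chain are re-enumerated by one and the same permutation. These cells witness (C2).
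\end{proof}

\begin{proposition}\label{prop:cut}
Let $R$ be $\aleph_1$-saturated, with finitely many orbits and $\gr(R)<c_1(m)$. Delete all but $m$ cells from each large class. The remaining structure $M$ is monadically stable.
\end{proposition}

\begin{proof}
Suppose not. By Fact~2, Proposition~\ref{prop:local} applies; fix the formulas it provides. By saturation and the finiteness of the number of orbits, there is $N\ge K$ with the following property: if a point lies in a cell with $N$ cells on each side, in a chain defined by these formulas, then it lies in an inner cell of an infinite chain. Take a defined chain with $2N+m+1$ cells in $M$. By Lemma~\ref{lem:agree}, the middle $m+1$ of them belong to one large class, a contradiction.
\end{proof}

\section{Splittings}\label{sec:split}

A \emph{similarity} of $R$ is a permutation $g$ of $E$ such that $a\equiv a'$ if and only if $ga\equiv ga'$. It permutes the finitely many types of length at most $m$. So every group of similarities has a subgroup of finite index consisting of automorphisms. Working with similarities will keep the number of orbits bounded during an induction.

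A \emph{splitting} of $R$ consists of a set $X\subseteq E$ and a structure $R^*$ on $E\setminus X$, of finite signature and arity at most $m$, satisfying the conditions below. The components of $R^*$ are called \emph{parts}, $\equiv^*$ denotes equality of types in $R^*$, and $a,a'$ are tuples of $E\setminus X$.
\begin{itemize}
\item[(S1)] If $a\equiv^*a'$, then $a\equiv a'$ over the complement in $E$ of the parts meeting $a$ or $a'$.
\item[(S2)] If $a\equiv a'$ over the complement of finitely many parts, then $a\equiv^*a'$.
\item[(S3)] Every tuple has a copy in $R^*$ avoiding any finitely many given parts.
\item[(S4)] Every connected tuple of $R^*$ of length at most $m$ is an edge.
\end{itemize}
The splitting is \emph{invariant} under a group $G$ of similarities if $G$ preserves $X$ and permutes the parts. By (S1) and (S2), $G$ then acts by similarities on $R^*$. It also preserves the edges of $R^*$, since by (S3) and (S4) these are the tuples of length at most $m$ of which no copy meets two parts.

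\subsection{Splitting a monadically stable structure}

We regard a structure together with a group acting on it as a two-sorted structure.

\begin{lemma}\label{lem:split}
Let $M$ be monadically stable. Let $\Gamma$ be a group of similarities with finitely many orbits, such that $(M,\Gamma)$ is $\aleph_1$-saturated, and let $F$ be the union of the finite orbits. Then $M$ has a $\Gamma$-invariant splitting $(F,M^*)$ in which every part has an infinite orbit. The structure $M^*$ is definable with parameters in the expansion of $M$ by the orbits.
\end{lemma}

\begin{proof}
Forking is computed in this expansion, and always over $F$. Quantifier-free types still refer to $M$. A subgroup of finite index of $\Gamma$ acts by automorphisms fixing $F$ pointwise. Hence no point outside $F$ is algebraic over $F$, and there are finitely many complete $1$-types over $F$.

Put $A=\operatorname{acl}^{\rm eq}(F)$. For a tuple $b$ outside $F$, let $\tau(b)$ be the quantifier-free part of the global nonforking extension of its complete type over $A$. Thus $\tau(b)=\tau(b')$ if and only if $b\equiv_{Fc}b'$ for every $c$ independent of $bb'$.

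\smallskip\noindent\textbf{Claim.} \emph{In each length, $\tau$ takes finitely many values, and its fibres are $A$-definable.}

If $\phi(x,y)$ witnesses that a point $x$ forks with a point $y$, then $\phi(\cdot,y')$ forks for every $y'$ with the complete type of $y$ over $F$. That type is isolated. Dependence of points is therefore an open condition, and by Fact~3 independence of tuples is a closed one. By stationarity, restriction is a continuous bijection from the compact space of complete types over $A$ of independent pairs $(b,c)$ to the product $S_b(A)\times S_c(A)$. It is thus a homeomorphism. Each atomic formula over $F$ consequently agrees, on independent pairs, with a finite union of clopen rectangles. There are finitely many such formulas, and the claim follows.

\smallskip
For independent $b,c$, the value $\tau(bc)$ depends only on $\tau(b)$ and $\tau(c)$; write it $\tau(b)\otimes\tau(c)$. This product is associative, and commutative up to the order of the variables. A tuple of length at most $m$ is \emph{tight} if it has no partition into nonempty $b,c$ with $\tau(bc)=\tau(b)\otimes\tau(c)$. Take as the relations of $M^*$ the fibres of $\tau$ which consist of tight tuples.

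If $\tau(bc)=\tau(b)\otimes\tau(c)$, no tight subtuple meets both $b$ and $c$. By induction, the components of a tuple $a$ of length at most $m$ are tight, and $\tau(a)$ is the product of their values. This gives (S4), and shows that $a\equiv^*a'$ if and only if $\tau(a)=\tau(a')$.

If $a\equiv^*a'$ and $c$ lies in other parts, then $ac\equiv^*a'c$, so $ac\equiv_Fa'c$. This is (S1). By Fact~3, each part lies in one dependence class. Any tuple has an $A$-conjugate independent of a given finite set, hence avoiding finitely many given parts. This gives (S3). It also gives (S2), by moving a tuple $c$ which distinguishes $\tau(a)$ from $\tau(a')$.

Elements of $\Gamma$ permute the $F$-definable sets. So they preserve independence, equality of values of $\tau$, and tightness. Finally, each infinite orbit is definable and contains infinitely many independent points, so it meets infinitely many parts.
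\end{proof}

\subsection{The decomposition terminates}

Let $C$ be a part of finite diameter in Lemma~\ref{lem:split}. It is definable. The restriction of $M^*$ to $C$, with the stabilizer of $C$ in $\Gamma$, again satisfies the hypotheses of that lemma. The orbits of the stabilizer are the traces on $C$ of the orbits of $\Gamma$. We may therefore split again.

\begin{proposition}\label{prop:depth}
This process cannot be continued indefinitely.
\end{proposition}

\begin{proof}
Suppose that it yields $(M_j,\Gamma_j)$ with base sets $C_0\supsetneq C_1\supsetneq\cdots$. The translates of $C_j$ under $\Gamma_0$ are equal or disjoint, and $\Gamma_j$ is the stabilizer of $C_j$. From (S1) and (S2), by induction, we get for $i\le j$:
\begin{equation}\label{eq:outside}
\text{tuples of $C_j$ have the same type in $M_j$ iff they have the same type in $M_i$ over $C_i\setminus C_j$.}
\end{equation}

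An edge \emph{leaves} a set if it has points inside and outside it. For $j\ge1$ the structure $M_j$ is connected, so some edge of $M_j$ leaves $C_{j+1}$. Let $k_j$ be the least number of points that such an edge has in $C_{j+1}$, and put $k=\liminf k_j$. After discarding initial terms, we may assume that $k_j\ge k$ for all $j$ and that $\Gamma_0$ preserves the edges of $M_0$.

\smallskip\noindent\textbf{Claim 1.} \emph{For $i\le j$, every edge of $M_i$ leaving $C_{j+1}$ has at least $k$ points in $C_{j+1}$.}

Use downward induction on $i$; the case $i=j$ is clear. Write a counterexample as $bcf$, with $b\subseteq C_{j+1}$, $c\subseteq C_{i+1}\setminus C_{j+1}$ and $f$ outside $C_{i+1}$. By induction, no edge of $M_{i+1}$ within $bc$ meets both $b$ and $c$. Take a copy $c'$ of $c$ in $M_i^*$ avoiding the parts which meet $bf$. Then $bc\equiv^*bc'$, so $bc'f$ is an edge of $M_i$ by (S1). It leaves $C_{i+1}$ and has fewer than $k$ points in it, a contradiction.

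\smallskip
Now fix $j\ge1$ with $k_j=k$, and an edge $bc$ of $M_j$ leaving $C_{j+1}$, whose trace $b$ on $C_{j+1}$ has $k$ points. Let $b^1$ be the first entry of $b$.

\smallskip\noindent\textbf{Claim 2.} \emph{There are an atomic formula $\rho$ of $M_0$ and tuples $e,e'$ such that
\[
\theta_j(x):\quad\exists y\,\bigl(\rho(x,y,e)\wedge\neg\rho(x,y,e')\bigr)
\]
holds at $hb^1$ for every $h\in\Gamma_{j+1}$ acting as an automorphism of $M_{j+1}$, and fails throughout $gC_{j+1}$ for every $g\in\Gamma_0$ such that $gC_j$ avoids $ee'$.}

Take a copy $c'$ of $c$ in $M^*_{j-1}$, inside a translate $C'\ne C_j$ of $C_j$. In $M^*_{j-1}$ the tuple $bc$ is an edge and $bc'$ is not. Put $W=C_0\setminus(C_j\cup C')$. By (S1), (S2) and~\eqref{eq:outside}, in $M_0$ we have
\[
c\equiv_Wc',\qquad bc\not\equiv_Wbc'.
\]
So some atomic formula $\rho$ takes different values at $(b_0,e)$ and $(b_0,e')$. Here $b_0\subseteq b$ is nonempty, $e$ consists of a nonempty subtuple of $c$ and points of $W$, and $e'$ is the corresponding tuple for $c'$. Exchange $e$ and $e'$ if necessary, so that $\rho(b_0,e)$ holds. Claim~1 gives $b_0=b$.

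The first assertion now follows from~\eqref{eq:outside}, as $ee'$ avoids $C_{j+1}$. For the second, note that $gC_j\subseteq W$. If $x\in gC_{j+1}$ and $\rho(x,y,e)$ holds, Claim~1, translated by $g$, puts all $k$ entries of $xy$ in $gC_{j+1}$. Hence $\rho(x,y,e')$ holds too. This proves Claim~2.

\smallskip
For infinitely many $j$ the points $b^1$ lie in one orbit of $\Gamma_0$. Take such indices $j_1<\dots<j_N$, with gaps at least $2$, and let $x$ be the point $b^1$ for $j_N$. After translating each chosen edge by an element of $\Gamma_{j_l+1}$, we may assume that $b^1=x$ for every $j_l$. Apply Claim~2, and let $P$ be the finite set of all the parameters obtained.

The orbit of $C_{j_l+2}$ under $\Gamma_{j_l+1}$ is infinite. So there is $h_l\in\Gamma_{j_l+1}$ which acts as an automorphism of $M_i$ for all $i\le j_l+1$ and moves $C_{j_l+2}$ off $P$. By Claim~2,
\[
\theta_{j_q}(h_lx)\text{ holds}\iff q\le l.
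\]
There are finitely many choices for $\rho$, and $N$ is arbitrary. This contradicts the stability of $M_0$.
\end{proof}

\subsection{Restoring the chains}

Given disjoint infinite chains in $R$, a \emph{unit} is the union of the cells of one chain, or a single point outside all the chains. We call $R$ \emph{prepared} if it comes with:
\begin{itemize}
\item such a family of chains, and a group $G$ of similarities which has at most $t$ orbits and permutes the units;
\item a restriction $M$, obtained by keeping only $m$ cells of each chain;
\item a group $\Gamma$ such that $(M,\Gamma)$ satisfies the hypotheses of Lemma~\ref{lem:split}, which permutes the traces of the units on $M$ and induces the same permutation group on the units as $G$.
\end{itemize}

\begin{lemma}\label{lem:prepare}
If $R$ has at most $t$ orbits and $\gr(R)<c_1(m)$, then some elementary extension of $R$ can be prepared.
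\end{lemma}

\begin{proof}
Pass to an $\aleph_1$-saturated ultrapower of $(R,\Aut R)$, still written $(R,G)$. Its large classes are permuted by $G$, and they are disjoint chains by Lemmas~\ref{lem:agree} and~\ref{lem:glue}. Take $M$ from Proposition~\ref{prop:cut}. For $g\in G$, slides in the individual chains combine to an isomorphism $gM\to M$. The composite is an automorphism of $M$ acting on the units as $g$ does. Let $\Gamma$ be generated by these composites. It has finitely many orbits, since each unit has at most $m^2$ points in $M$. An ultrapower of all these data has the required saturation.
\end{proof}

\begin{lemma}\label{lem:restore}
Let $R$ be prepared. The splitting $(F,M^*)$ extends to a $G$-invariant splitting $(X,R^*)$ of $R$. The set $X$ is a finite union of units. The parts are unions of units, their traces on $M$ are the parts of $M^*$, and they have finitely many isomorphism types. The restriction of $R^*$ to any part of finite diameter is prepared, with the induced data.
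\end{lemma}

\begin{proof}
The set $F$ is a union of traces of units; let $X$ be the union of these units. Consider a chain outside $X$. By (S2), its slides within $M$ preserve types in $M^*$. By (S1), some permutation of its $m$ cells is not an automorphism of $M^*$, since some permutation is not an automorphism of $M$. These cells thus form a chain of $M^*$. Some edge contains two whole cells, and by sliding, any two cells lie in a common edge. So they all lie in one part.

Declare that a tuple of $E\setminus X$ satisfies a relation of $R^*$ if, after being slid into $M$ in each chain, it satisfies that relation of $M^*$. Two ways of doing this differ by slides within $M$, so the definition is consistent. The chains outside $X$ are chains of $R^*$. The parts are those of $M^*$ with the deleted cells restored, and finiteness of the diameter is unaffected.

Conditions (S1), (S2) and (S4) can be checked on tuples of total length at most $m$, so they transfer by sliding. As $G$ and $\Gamma$ act alike on units, $G$ preserves $X$ and permutes the parts with infinite orbits. A subgroup of finite index acts by automorphisms on $R^*$. This gives (S3), by Neumann's lemma, and shows that there are finitely many isomorphism types of parts. The stabilizer of a part has at most $t$ orbits on it, and the last assertion follows.
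\end{proof}

We fix some notation for this splitting. Let $\widehat R$ be the sum of $R^*$, a structure $\Ch_k(L)$ for each chain in $X$, and the remaining points of $X$. Mark each unit in $X$ by its own unary relation. By (S1) and (C1), \emph{$R$ is a reduct of $\widehat R$}.

A \emph{test set} is a finite set $P$ which contains, for each tuple $c$ of length at most $m$, a tuple $c_P$ of the same type in $\widehat R$. A tuple of $E\setminus X$ is \emph{far} if it avoids the parts meeting $P$. If $a$ is far and $c$ avoids the parts meeting $a$, then $ac$ and $ac_P$ have the same type in $\widehat R$, hence in $R$. With (S1) and (S2), this gives
\begin{equation}\label{eq:test}
a\equiv^*a'\iff a\equiv_Pa'\qquad\text{for far }a,a'.
\end{equation}
By (S3) every tuple has a far copy. Also, $\Ch_k(L)$ has polynomially bounded profile. So, with $p=|P|$,
\begin{equation}\label{eq:compare}
\Phi_{R^*}(n)\le(n+p)^p\,\Phi_R(n+p),\qquad \Phi_R(n)\le n^{O(1)}\,\Phi_{R^*}(n).
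\end{equation}
In particular $\gr(C)\le\gr(R)$ for every infinite part $C$. Here and below, a part carries the structure induced by $R^*$.

\section{Parts of infinite diameter}\label{sec:lines}

Put $D=2t+200$ and $c_2(m,t)=2^{1/(19mD)}$.

\begin{proposition}\label{prop:line}
Let $C$ be a connected structure of infinite diameter and arity at most $m$. Suppose that a group of similarities with at most $t$ orbits preserves its edges, and that $\gr(C)<c_2(m,t)$. Then:
\begin{itemize}
\item[(i)] every ball of radius $7$ has at most $19m$ points and admits a map to $\Z$ changing distances by at most $2$;
\item[(ii)] every point is within distance $6$ of one fixed two-way infinite geodesic $(\gamma_i)$;
\item[(iii)] deleting any point leaves two infinite components, and $C$ is a thin line.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Put $r=t+7$. Take a geodesic $x_0,\dots,x_{3r(n+1)}$ and edges $e_i\ni x_{i-1},x_i$, and let $B=\bigcup e_i$. Suppose that for each $1\le i\le n$ a path of at most $r$ edges leads from $x_{3ri}$ to a point outside $B$. Let $Y_i$ consist of the points of these edges outside $B$. For $I\subseteq\{1,\dots,n\}$ put $S_I=B\cup\bigcup_{i\in I}Y_i$.

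The ball of radius $3ri+r$ about $x_0$, computed in $S_I$, depends only on $I\cap[1,i]$. For fixed $I\cap[1,i-1]$, it is strictly larger when $i\in I$. So the $S_I$, with $x_0$ named, are pairwise non-isomorphic. If this were possible for all $n$, Lemma~\ref{lem:code} would give $\gr(C)\ge2^{1/(4mr)}$, which is false.

Hence some ball of radius $r$ lies in such a set $B$. Sending $y\in B$ to an index $i$ with $y\in e_i$ changes distances by at most $2$, and has fibres of size at most $m$. Every orbit comes within distance $t$ of the centre of the ball, and (i) follows.

\smallskip
(ii) By (i) the structure is locally finite. It has finitely many orbits, so K\"onig's lemma gives a two-way infinite geodesic. Suppose that $z$ is at distance exactly $7$ from it, with nearest point $\gamma_0$. Under the map in (i), each of $z,\gamma_7,\gamma_{-7}$ is sent to distance between $5$ and $9$ from the image of $\gamma_0$. Two of them are sent to the same side, so they are at distance at most $6$ in $C$. But their mutual distances are at least $7$. This proves (ii).

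Let $\pi(y)$ be the index of a point of the geodesic nearest to $y$. This map changes distances by at most $12$, and its fibres have at most $19m$ points. So $C$ is a line.

\smallskip
(iii) Let $v\in C$. A point $y$ with $|\pi(y)-\pi(v)|\ge20$ is joined to the corresponding tail of the geodesic by edges avoiding $v$. So $C\setminus\{v\}$ has one or two infinite components. Call $v$ \emph{avoidable} in the first case. This property is constant on orbits. If no point is avoidable, then $C$ is thin, with $e=20$.

Suppose that $v$ is avoidable. A path joining the two tails in $C\setminus\{v\}$ has a minimal subpath going from $\pi\le\pi(v)-20$ to $\pi\ge\pi(v)+20$. Joining its ends to the geodesic gives a detour around $v$ within the window $|\pi-\pi(v)|\le60$.

Choose avoidable points $v_i$ within distance $t$ of $\gamma_{Di}$, for $1\le i\le n$. Their $\pi$-values differ by at least $188$. Put
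\[
S_I=\pi^{-1}[-D,D(n+1)]\setminus\{v_i:i\notin I\}.
\]
Thanks to the detours, each $v_i$ with $i\in I$ is in the component of $\gamma_0$ in $S_I$.

Let $I$ and $I'$ first differ at $i\in I$. Put $J=I\cup\{i+1,\dots,n\}$, and let $s$ be the distance from $\gamma_0$ to $v_i$ in $S_J$. A path from $\gamma_0$ to $v_l$, with $l>i$, passes through a point $y$ with $|\pi(y)-\pi(v_i)|\le13$. This point is within distance $25$ of $v_i$ in $S_J$, and further than that from $v_l$. So the ball of radius $s$ about $\gamma_0$ in $S_J$ contains no such $v_l$. It therefore equals the corresponding ball in $S_I$, and strictly contains the one in $S_{I'}$. Lemma~\ref{lem:code} gives $\gr(C)\ge c_2(m,t)$, a contradiction.
\end{proof}

For a structure $C$, let $\kappa_C(n)$ count the isomorphism types of nonempty connected subsets of size at most $n$. For a tuple $b$, let $\kappa^b_C(n)$ count those which contain a copy of $b$.

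\begin{lemma}\label{lem:linecount}
If $C$ is a thin line, then $\kappa_C(n)\asymp\kappa_C^b(n)\asymp n$ for every tuple $b$.
\end{lemma}

\begin{proof}
For the lower bound, start with a finite connected set containing $b$ and add one edge at a time. For the upper bound, let $S$ be a connected $n$-set, and let $y\in S$ minimize $\pi$. Some point of $S$ is at distance $\operatorname{diam}(S)-O(1)$ from $y$, distances being measured in $C$. By an automorphism, move $y$ into a fixed finite set. One end of the interval spanned by $\pi(S)$ is then bounded. Thinness and the value of $n$ leave boundedly many choices for the other end, and for $S$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Preliminary steps}

For integers $k,r\ge1$, say that a non-decreasing function $f$ has \emph{class}
\[
(0,k)\text{ if }f\asymp n^k,\qquad (1,k)\text{ if }\log f\asymp n^{k/(k+1)},\qquad (r+1,k)\text{ if }\log f\asymp \frac n{(\log_rn)^{1/k}}.
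\]
Growth increases with the lexicographic order on classes. Classes $(r,k)$ with $r\ge1$ are unaffected by polynomial factors and bounded shifts.

Suppose that $f(n)$ counts objects of positive size at most $n$. Let $\Eu f(n)$ count the multisets of these objects of total size at most $n$. Sharper forms of the next lemma, under sharper hypotheses, are classical; see~\cite{Bra,Cam}.

\begin{lemma}\label{lem:euler}
If $f$ is subexponential, so is $\Eu f$. If $f$ has class $(r,k)$, then $\Eu f$ has class $(r+1,k)$.
\end{lemma}

\begin{proof}
For $\lambda>0$ and $q=\lfloor n/s\rfloor\geq1$ we have
\[
(f(s)/q)^q\le\Eu f(n)\le e^{\lambda n}\prod_{o}\bigl(1-e^{-\lambda|o|}\bigr)^{-1},
\]
where $o$ runs over the objects. If $f$ is subexponential, the product converges for every $\lambda$, which gives the first assertion.

If $r=0$, the logarithm of the product is $\sum_{l\ge1}l^{-1}O((\lambda l)^{-k})=O(\lambda^{-k})$. Take $\lambda=n^{-1/(k+1)}$, and take $s$ to be a large constant times $n^{1/(k+1)}$.

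If $r\ge1$, write $\log f(s)\asymp s/g(s)$, where $g(s)$ is $s^{1/(k+1)}$ for $r=1$ and $(\log_{r-1}s)^{1/k}$ otherwise. Whenever $s/g(s)\asymp\log n$, we have $g(s)\asymp(\log_rn)^{1/k}$. For the lower bound take the least $s$ with $f(s)\ge n^2$. For the upper bound take the least $s$ with $f(s)>\sqrt n$. Objects smaller than $s$ contribute a factor at most $(n+1)^{\sqrt n}$. There are $\exp O(n\log s/s)$ choices for the list of sizes of the other objects, and then $\exp O(n/g(s))$ choices for those objects.
\end{proof}

The following lemma is the source of the integer exponents.

\begin{lemma}\label{lem:poly}
Let $R$ be infinite, prepared and of finite diameter, and suppose that all its parts are finite. There is an integer $k\geq1$ such that $\kappa_R$ and all the $\kappa_R^b$ have class $(0,k)$.
\end{lemma}

\begin{proof}
Replacing the orders of the chains in $X$ by $\Q$ does not change the age, so assume this is done. Call the parts, and the cells of these chains, \emph{blocks}. A finite restriction of $\widehat R$ is described by a vector of fixed length, which records the remaining points of $X$ and counts the traces of each kind on blocks. So $\Phi_R$ is polynomially bounded, and $\Phi_R(n)\asymp n^d$ for an integer $d$ by Fact~1. Moreover:
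\begin{equation}\label{eq:delete}
\text{deleting boundedly many points from a finite set yields boundedly many isomorphism types.}
\end{equation}

Call a nonempty finite connected structure \emph{free} if the age of $R$ is closed under taking the sum with it. The number $d'$ of free isomorphism types is finite, since $\Phi_R$ is polynomially bounded. Adding free components to connected sets which are not free gives
\[
\kappa_R(n)\,n^{d'}\lesssim\Phi_R(2n).
\]

For the converse, take a connected test set $P$ and a finite set $Y$. Move $Y$ so that it avoids the blocks meeting $P$, and so that in each chain its cells come after those meeting $P$. Let $Z$ be a component of $P\cup Y$ not containing $P$, and let $Z_1$ be a nonempty trace of $Z$ on a block.

The set $Z_1$ is not a whole cell of a chain. Otherwise take an edge containing at least two whole cells of that chain. Write it as $uc$, where $u$ is its last whole cell in the chain. Then $Z_1c_P$ is an edge joining $Z$ to $P$.

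It follows that no edge consists of a nonempty $z\subseteq Z_1$ and a nonempty $c$ outside the block, since $zc_P$ would again be an edge. Hence $Z=Z_1$. A copy of $Z$ in an unused block is a new component, so $Z$ is free. Thus $P\cup Y$ is the sum of one connected structure and free ones. By~\eqref{eq:delete},
\[
\Phi_R(n)\lesssim\kappa_R(n+|P|)\,n^{d'}.
\]
So $\kappa_R(n)\asymp n^{k}$ with $k=d-d'$, and $k\ge1$ because $R$ is infinite and connected.

As the diameter is finite, boundedly many points suffice to extend a connected set to a connected set containing $b$. By~\eqref{eq:delete}, $\kappa_R^b$ has the same class.
\end{proof}

\begin{lemma}\label{lem:step}
Let $R$ be prepared, with at least one infinite part. Suppose that for each infinite part $C$, the functions $\kappa_C$ and all $\kappa_C^b$ have a common class. Let $(r,k)$ be the largest of these classes. Then $\Phi_R$ has class $(r+1,k)$. If $R$ has finite diameter, so do $\kappa_R$ and all the $\kappa_R^b$.
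\end{lemma}

\begin{proof}
There are finitely many isomorphism types of parts, so $\kappa_{R^*}$ has class $(r,k)$. By (S3), $\Phi_{R^*}=\Eu\kappa_{R^*}$. Lemma~\ref{lem:euler} and~\eqref{eq:compare} give the class of $\Phi_R$, and with it the upper bound for $\kappa_R$.

Assume that $R$ has finite diameter. Take a connected test set $P$ and a part $C$ of class $(r,k)$. Some edge of $R$ leaves $C$; let $b$ be its trace on $C$. Every far copy of $b$ in $R^*$ lies in an edge of $R$ whose remaining points, at least one, belong to $P$.

\smallskip\noindent\textbf{Claim.} \emph{If $Y$ is far, is connected in $R^*$ and contains a copy of $b$, then $P\cup Y$ is connected in $R$.}

Let $Y_1\neq\emptyset$ be the set of points of $Y$ in the component of $P$, and put $Y_2=Y\setminus Y_1$. Take a far copy $Y_2'$ of $Y_2$ in $R^*$, avoiding the part containing $Y$. Suppose that $y'c$ is an edge of $R$, with nonempty $y'\subseteq Y_2'$ and $c\subseteq P\cup Y_1$. Then $y'c_P$ is an edge, and by~\eqref{eq:test} some edge joins $Y_2$ to $P$. This is impossible. So neither $Y_2$ nor $Y_2'$ has edges to $P\cup Y_1$, and $Y_1Y_2\equiv_PY_1Y_2'$. By~\eqref{eq:test} the set $Y_1Y_2'$ is connected in $R^*$, which forces $Y_2=\emptyset$.

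\smallskip
Realize any multiset of such sets $Y$ in distinct far parts, and add $P$. The result is connected in $R$. By~\eqref{eq:test}, it determines the multiset once $P$ is named. With $p=|P|$ we get
\[
\Eu\kappa_C^b(n)\le(n+p)^p\,\kappa_R(n+p),
\]
so $\kappa_R$ has class $(r+1,k)$. Finally, boundedly many points suffice to extend a connected set to one containing a prescribed tuple. This loses only a polynomial factor.
\end{proof}

\subsection{Final step}

Put $c(m,t)=\min(c_1(m),c_2(m,t))$. Clearly (d) implies (b), and (b) implies (a). By Lemmas~\ref{lem:linecount} and~\ref{lem:euler}, thin lines have subexponential profile, and the operations defining slender structures preserve this property. So (c) implies (b).

Assume (a). By Lemma~\ref{lem:prepare} we may suppose that $R$ is prepared. Split it by Lemma~\ref{lem:restore}, and keep splitting the infinite parts of finite diameter. By Proposition~\ref{prop:depth} there is no infinite descending sequence of parts. By~\eqref{eq:compare}, every infinite part $C$ which arises has $\gr(C)<c(m,t)$. Its stabilizer preserves its edges and has at most $t$ orbits on it.

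We prove by well-founded induction that each such $C$ is slender, and that $\kappa_C$ and all the $\kappa_C^b$ have a common class. If $C$ has infinite diameter, this follows from Proposition~\ref{prop:line} and Lemma~\ref{lem:linecount}. Otherwise $C$ is a reduct of $\widehat C$. The latter is a sum of slender structures of finitely many isomorphism types, so $C$ is slender. Lemma~\ref{lem:poly} or Lemma~\ref{lem:step} gives the class.

In the same way $R$ is slender, as a reduct of $\widehat R$. This is (c). If all the parts of $R$ are finite, its profile is polynomially bounded, and Fact~1 gives (d). Otherwise $\Phi_R$ has a class $(r,k)$ with $r\ge1$, by Lemma~\ref{lem:step}. Since $\varphi_R(n)\le\Phi_R(n)\le(n+1)\varphi_R(n)$, we again have (d). \qed

\section{Proofs of Theorem~\ref{thm:prim} and Corollary~\ref{cor:finite}}\label{sec:prim}

\begin{proof}[Proof of Theorem~\ref{thm:prim}]
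An infinite structure has profile constantly $1$ exactly when it is chainable in the sense of Fra\"iss\'e. Chainability can be checked on finitely many relations at a time~\cite[Section~1.2 and Lemma~2.18]{PT}. Forgetting relations preserves primitivity and does not increase the profile. So we may assume that the signature is finite and $\gr(R)<c(m,1)$. Put $G=\Aut R$.

\smallskip\noindent\emph{Case 1: an atomic formula has the order property.} By Proposition~\ref{prop:local}, some chain of $R$ has two inner cells. By Lemma~\ref{lem:agree}, inner cells are finite blocks of imprimitivity, hence single points. By (C1), the inner cells of this chain form a monomorphic part in the sense of~\cite{PT}: finite sets of equal size which agree outside it are isomorphic. The maximal monomorphic parts form a $G$-invariant partition~\cite[Proposition~2.12]{PT}. So $E$ is a monomorphic part, and $\varphi_R=1$.

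\smallskip\noindent\emph{Case 2: no atomic formula has the order property.} Then $R$ is monadically stable. Apply Lemma~\ref{lem:split} to an $\aleph_1$-saturated ultrapower $(R',G')$ of $(R,G)$. Here $F=\emptyset$, and $R'$ is prepared with no chains. By elementarity, every definable $G'$-invariant equivalence relation is trivial. In particular, all points have the same type in $R'^*$.

If the parts have finite diameter, they form a definable partition, so they are singletons. Every permutation is then an automorphism, and $\varphi_R=1$.

Otherwise Proposition~\ref{prop:line} applies to the parts. So $R'$ carries a definable $G'$-invariant graph, without isolated vertices, which satisfies~(i) of that proposition. This is a first-order property of the parameters, so $R$ carries such a $G$-invariant graph. It is connected by primitivity. The proof of~(ii) then gives a surjection $\pi:E\to\Z$ with bounded fibres which changes distances by at most $12$.

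Put $L=\pi^{-1}(-\infty,0]$. For each $g\in G$, the set $gL$ differs by finitely many points from $L$ or from its complement. The elements of the first kind form a subgroup $G^+$ of index at most $2$, which is transitive by primitivity. The map
\[
\delta(g)=|gL\setminus L|-|L\setminus gL|
\]
is a homomorphism $G^+\to\Z$. For $g\in G^+$, the set $gL$ differs by boundedly many points from $\pi^{-1}(-\infty,\pi(g\gamma_0)]$. So $\delta$ is nonzero, and it is bounded, hence zero, on the stabilizer of $\gamma_0$. Conjugation in $G$ changes $\delta$ at most by a sign. Therefore $\delta^{-1}(2\delta(G^+))$ is a normal subgroup of $G$ with exactly two orbits. This contradicts primitivity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Take $1<c<c(2,1)$. Let $(R',G')$ be a nonprincipal ultraproduct of the members of $\mathcal F$ with their automorphism groups. Every finite induced subgraph of $R'$ occurs in a member of $\mathcal F$. So it suffices to refute $\gr(R')<c(2,1)$.

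In a graph the cells of a chain would be single points, and (C1) would contradict (C2). By Proposition~\ref{prop:local} we are therefore in Case~2 above. Since $R'$ is neither complete nor empty, its parts satisfy Proposition~\ref{prop:line}. Edges have at most two points, so by~(iii) every point lies on the geodesic. The parts are thus two-way infinite paths, and all pairs which are non-adjacent in these paths have the same type.

Hence some member of $\mathcal F$ carries an invariant $2$-regular graph $\Delta$, such that the pairs outside $\Delta$ are all edges or all non-edges. By primitivity $\Delta$ is a cycle. The member contains all or none of the edges of $\Delta$, as otherwise it would have an invariant perfect matching. So it is one of the excluded graphs.
\end{proof}

\appendix
\section{Examples}\label{sec:examples}

\subsection{The pieces of the classification}

\begin{example}\label{ex:cells}
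Take a perfect matching whose edges are indexed by $\Q$. Add the $4$-ary relation which says that $\{x,y\}$ and $\{z,w\}$ are edges, the first preceding the second. This reduct of $\Ch_2(\Q)$ is transitive and $\omega$-categorical. A finite restriction is determined by its numbers of edges and of unmatched points, so $\varphi(n)=\lfloor n/2\rfloor+1$. The orbits on $n$-sets, however, correspond to compositions of $n$ into parts $1$ and $2$, and are counted by the Fibonacci numbers.
\end{example}

\begin{example}
The two-way infinite path is a thin line, and its profile is the partition function. The hypergraph on $\Z$ with edges $\{2i,2i+1,2i+2\}$ is another thin line. The Cayley graph of $\Z$ with generators $1$ and $2$ is a line which is not thin. Its profile is at least exponential, by Proposition~\ref{prop:line}.
\end{example}

\subsection{The role of the hypotheses}

\begin{example}\label{ex:constants}
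For $m\ge3$, take as points the edges of the $m$-regular tree, with one $m$-ary relation holding on the edges at a vertex. The automorphism group is transitive on pairs at each distance, and each sphere of positive radius contains two adjacent points. So the group is primitive. An $n$-point restriction is determined by a forest with at most $n/(m-1)$ vertices. Hence $1<\gr\le4^{1/(m-1)}$, and the constants in Theorems~\ref{thm:main} and~\ref{thm:prim} must depend on $m$.

Next, attach a pendant vertex to every $t$-th vertex of the two-way infinite path. This graph has at most $t+1$ orbits and $1<\gr\le2^{1/t}$. So the constant in Theorem~\ref{thm:main} must also depend on $t$.
\end{example}

\begin{example}\label{ex:squares}
For each $j\ge1$, take a two-way infinite path and attach two pendant vertices at points at distance $j^2$. Let $R$ be the sum of infinitely many copies of each of these graphs. Connected restrictions with two branch vertices dominate the count, and $\kappa_R(n)\asymp n^{5/2}$. The case $r=0$ of Lemma~\ref{lem:euler} holds for real $k>0$, with the same proof, and gives $\log\varphi_R(n)\asymp n^{5/7}$. This rate is not on the scale of Theorem~\ref{thm:main}. The assumption on the number of orbits therefore cannot be dropped, even for graphs.
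\end{example}

\begin{thebibliography}{BBSS09}

\bibitem[BS85]{BS} J.~T. Baldwin and S.~Shelah. Second-order quantifiers and the complexity of theories. \emph{Notre Dame J. Formal Logic} 26 (1985), 229--303.

\bibitem[BBSS09]{BBSS} J.~Balogh, B.~Bollob\'as, M.~Saks and V.~T. S\'os. The unlabelled speed of a hereditary graph property. \emph{J. Combin. Theory Ser. B} 99 (2009), 9--19.

\bibitem[Bra22]{Bra} S.~Braunfeld. Monadic stability and growth rates of $\omega$-categorical structures. \emph{Proc. London Math. Soc.} 124 (2022). arXiv:1910.04380.

\bibitem[BL21]{BL2} S.~Braunfeld and M.~C. Laskowski. Worst case expansions of complete theories. arXiv:2107.10920.

\bibitem[BL22]{BL} S.~Braunfeld and M.~C. Laskowski. Existential characterizations of monadic NIP. arXiv:2209.05120.

\bibitem[Cam90]{Cam} P.~J. Cameron. \emph{Oligomorphic Permutation Groups}. Cambridge University Press, 1990.

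\bibitem[FT20]{FT} J.~Falque and N.~M. Thi\'ery. Classification of P-oligomorphic groups, conjectures of Cameron and Macpherson. arXiv:2005.05296.

\bibitem[Lac92]{Lac} A.~H. Lachlan. $\aleph_0$-categorical tree-decomposable structures. \emph{J. Symbolic Logic} 57 (1992), 501--514.

\bibitem[Mac85a]{Mac1} H.~D. Macpherson. Orbits of infinite permutation groups. \emph{Proc. London Math. Soc.} 51 (1985), 246--284.

\bibitem[Mac85b]{Mac2} H.~D. Macpherson. Growth rates in infinite graphs and permutation groups. \emph{Proc. London Math. Soc.} 51 (1985), 285--294.

\bibitem[OPPT23]{OPPT} P.~Ohlmann, M.~Pilipczuk, W.~Przybyszewski and S.~Toru\'nczyk. Canonical decompositions in monadically stable and bounded shrubdepth graph classes. arXiv:2303.01473.

\bibitem[Pou06]{Pou} M.~Pouzet. The profile of relations. arXiv:math/0703211.

\bibitem[PT13]{PT} M.~Pouzet and N.~M. Thi\'ery. Some relational structures with polynomial growth and their associated algebras I: Quasi-polynomiality of the profile. \emph{Electron. J. Combin.} 20(2) (2013), P1. arXiv:1402.3090.

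\bibitem[PT25]{PrT} W.~Przybyszewski and S.~Toru\'nczyk. Flipping and forking. arXiv:2505.16745.

\bibitem[Sim18]{Sim} P.~Simon. On $\omega$-categorical structures with few finite substructures. arXiv:1810.06531.

\bibitem[TZ12]{TZ} K.~Tent and M.~Ziegler. \emph{A Course in Model Theory}. Cambridge University Press, 2012.

\end{thebibliography}
\end{document}
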